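\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Sph}[1]{\mathcal{S}^{#1-1}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title{Fast Sketches of Convex Programs\\ with the Gaussian Sketch Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

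\begin{abstract}
A least-squares problem over a convex set can be solved approximately after its data are projected from $n$ rows to $m$ rows. Pilanci and Wainwright showed that a dense sub-Gaussian projection attains approximation ratio $1+\varepsilon$ with $m=O(\W^2/\varepsilon^2)$, where $\W$ is the Gaussian width of the transformed tangent cone. For fast projections, their bound for general cones and its later improvements lose at least logarithmic factors. We construct a data-independent sketch that can be applied to a vector in time $O(n\log n+m\operatorname{polylog}n)$, and for which $m\ge(1+\eta)(1+1/\varepsilon)\W^2$ rows suffice, for every convex set and any fixed $\eta>0$. In the worst case this size is optimal, including its leading constant. The same matrix satisfies Gordon's embedding theorem for arbitrary sets, with the Gaussian constant. In particular, it gives near-linear time Johnson--Lindenstrauss and restricted isometry transforms with the Gaussian order of rows, for any number of points and any sparsity.
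\end{abstract}

\section{Introduction}

Many estimators in statistics and signal processing minimize a quadratic cost over a convex set. When the number of observations $n$ is large, it is natural to compress the data by a random $m\times n$ matrix and to solve the smaller program. Two costs are then at stake. The sketch size $m$ governs storage and the work left to the solver, and the time needed to apply the matrix decides whether compression is worthwhile at all.

The two main theorems of Pilanci and Wainwright~\cite{PW} trade these costs against each other. Let $\W$ be the Gaussian width of the transformed tangent cone at the optimum. Their first theorem shows that a sub-Gaussian sketch with $O(\W^2/\varepsilon^2)$ rows gives approximation ratio $1+\varepsilon$, at a cost of $mn$ operations per vector. Their second treats randomized orthonormal systems (ROS). These cost only $O(n\log m)$, but the general bound involves a product of two squared widths as well as logarithmic factors.

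We show that this trade-off is unnecessary. A sketch built from five Hadamard transforms, random permutations and diagonal matrices attains ratio $1+\varepsilon$ with $(1+o(1))(1+1/\varepsilon)\W^2$ rows, whatever the constraint set.

Our work continues a line of research on fast embeddings of general sets. Bourgain et al.~\cite{BDN} analyzed sparse and Hadamard sketches for constrained least squares, with logarithmic losses. Oymak et al.~\cite{ORS} proved that a ROS embeds any set of width $\W$ with distortion $\delta$ using $O(\delta^{-2}\W^2\log^4n)$ rows. Recently, Sun and Xu~\cite{SX} obtained $O(\delta^{-2}\W^2\log^4(e+\W/\delta))$ rows with three Hadamard blocks, and asked whether a Hadamard-based embedding can reach $O(\delta^{-2}\W^2)$. Our Theorem~\ref{thm:embed} shows that it can, if permutations and a Gaussian diagonal are allowed.

Bounds without extra logarithms were known in more restricted settings. For subspaces, see the papers~\cite{CDDR,Yang}. For $p$ points or for $s$-sparse vectors, the transforms in~\cite{AL,AR,Jain} have optimal dimension, but run in time $O(n\log n)$ only while $\log p$ or $s$ is below roughly $\sqrt n$. Chiclana~\cite{Chi} treats further structured cones, also in a limited range. Derezi\'nski~\cite{Der} extends the sub-Gaussian bound of~\cite{PW} to sparse sketches that depend on the leverage scores of the data. The rate $1/\varepsilon$ for unconstrained problems goes back to Sarl\'os~\cite{Sar}, and Epperly and Webber~\cite{EW} determined the exact minimax expected error in that case. For general cones, sharp constants are known for dense matrices with Gaussian or other independent entries~\cite{Gor,OTH,OT}.

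Section~\ref{sec:main} defines the sketch and states the two theorems, and Section~\ref{sec:examples} specializes them. Section~\ref{sec:proofs} derives the theorems from two propositions. The principal one, a comparison between a structured matrix and a dense Gaussian matrix, is proved in Section~\ref{sec:compare}. Limitations are discussed in Section~\ref{sec:discussion}, and the appendices contain the remaining proofs.

\section{Statement of main results}\label{sec:main}

\subsection{Problem formulation}

Let $A\in\R^{n\times d}$ and $y\in\R^n$, and let $\cC\subseteq\R^d$ be convex. With $f(x)=\|Ax-y\|_2^2$, the original and sketched programs are
\[
x^*\in\arg\min_{x\in\cC}f(x),\qquad
\widehat x\in\arg\min_{x\in\cC}\|S(Ax-y)\|_2^2,
\]
where $S\in\R^{m\times n}$ and $m\le n$. We call the sketch \emph{$\varepsilon$-accurate} if every minimizer $\widehat x$ satisfies $f(\widehat x)\le(1+\varepsilon)f(x^*)$. The notion of $\delta$-optimality in~\cite{PW}, with $\delta\in(0,1)$, is the case $\varepsilon=2\delta+\delta^2\in(0,3)$.

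The tangent cone $\cK$ is the closure of $\{t(x-x^*):t\ge0,\ x\in\cC\}$. The Gaussian width of a bounded set $T$ is
\[
\W(T)=\E\sup_{v\in T}|\ip hv|,
\]
and $\W(A\cK)$ abbreviates $\W(A\cK\cap\Sph n)$, where $\Sph n$ is the unit sphere. Throughout, $h$ and $h'$ are standard Gaussian vectors, and $c,C,c_1,c_2$ are positive universal constants.

\subsection{A two-stage Hadamard sketch}

Fix a slack $\eta\in(0,1)$ and a failure probability $\zeta\in(0,1/3)$. Let $c_*$ be a sufficiently small universal constant, and let $C_*$ be a sufficiently large one. Put $\nu=c_*\eta^4$. Let $N$, and then $M$, be the smallest powers of two such that
\begin{equation}\label{eq:dims}
N\ge C_*\,m\,\nu^{-2}\log^6\frac{n+N}{\zeta},\qquad
M\ge C_*\,N\,\nu^{-4}\log^{C_*}\frac M\zeta .
\end{equation}
Pad the input with zeros to the smallest power of two $\bar n\ge\max\{n,N\}$. We write $H$ for the orthogonal Walsh--Hadamard matrix of the appropriate order. All random objects below are independent.

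The first stage is a ROS with permuted input,
\[
\Phi=\sqrt{\bar n/N}\;PHQ\in\R^{N\times\bar n},
\]
where $P$ samples $N$ coordinates uniformly with replacement and $Q$ is a uniform signed permutation matrix.

For the second stage, let $D_1\in\R^{M\times M}$ and $D_2\in\R^{N\times N}$ be diagonal matrices of uniform signs. Let $U$ and $V$ consist of the first $m$ and the first $N$ columns of $B=HD_1H$. With $g\sim N(0,I_M)$ and a uniform $M\times M$ permutation matrix $\Pi$, set
\begin{equation}\label{eq:sketch}
\Psi=\sqrt{M/m}\;U^T\diag(g)\,\Pi\,VD_2\in\R^{m\times N},
\qquad S=\Psi\Phi .
\end{equation}
The pattern of $\Psi$ is that of the Fastfood transform of Le et al.~\cite{LSS}. The differences are that $H$ is replaced by $HD_1H$, and that the inner dimension $M$ exceeds both outer dimensions.

Any $N$ coordinates of a Hadamard transform can be computed in $O(\bar n\log N)$ operations~\cite{AL}, and $\Psi$ costs $O(M\log M)$. With $L=\log(n/(\eta\zeta))$, the product $Sx$ therefore takes
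\begin{equation}\label{eq:time}
O\big(n\log(mL/\eta)+m(L/\eta)^{C}\big)
\end{equation}
arithmetic operations. For fixed $\eta$ and polynomially small $\zeta$, this is $n\operatorname{polylog}n$ for every $m$. It equals the ROS cost $O(n\log m)$ when $\log n\le m\le n/\log^Cn$.

\subsection{Guarantees for convex programs and for arbitrary sets}

\begin{theorem}[Guarantee for convex programs]\label{thm:main}
Let $\varepsilon\in(0,3]$, and suppose that
\begin{equation}\label{eq:size}
m\ge(1+\eta)\Big(1+\frac1\varepsilon\Big)\W^2(A\cK).
\end{equation}
Then the sketch~\eqref{eq:sketch} is $\varepsilon$-accurate with probability at least $1-\zeta-c_1e^{-c_2\eta^8m\varepsilon}$.
\end{theorem}

Compared with Theorem~1 of~\cite{PW}, this saves a factor of order $1/\varepsilon$ in size, identifies the constant, and replaces the time $mn$ by~\eqref{eq:time}. The parameter $\zeta$ affects the running time but not the sketch size. The gain in $\varepsilon$ alone is elementary, and Lemma~\ref{lem:det} below gives it for the earlier sketches as well. The main work lies in removing the logarithms and the constant for a fast matrix. This is also the content of the second theorem.

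\begin{theorem}[Guarantee for arbitrary sets]\label{thm:embed}
Let $T\subseteq\Sph n$ and $\delta\in(0,1]$, and suppose that $m\ge(1+\eta)\W^2(T)/\delta^2$. Then
\[
\sup_{v\in T}\big|\|Sv\|_2-1\big|<\delta
\]
with probability at least $1-\zeta-c_1e^{-c_2\eta^8m\delta^2}$.
\end{theorem}

\section{Some concrete instantiations}\label{sec:examples}

\subsection{Unconstrained least squares}

When $\cC=\R^d$, the cone $A\cK$ is the range of $A$, so that $\W^2(A\cK)\le\rank(A)$. Hence $(1+\eta)(1+1/\varepsilon)\rank(A)$ rows suffice. The next statement shows that the factor $1+1/\varepsilon$ in~\eqref{eq:size} cannot be lowered by any data-independent sketch, fast or not. It is a version in probability of the lower bound in expectation of Epperly and Webber~\cite[Theorem 2.2]{EW}, and is proved in Appendix~\ref{app:lower}.

\begin{proposition}[Optimality]\label{prop:lower}
Fix $\varepsilon>0$ and $\eta\in(0,1)$. Let $d$ be sufficiently large, let $m\le(1-\eta)(1+1/\varepsilon)d$, and let $n$ be sufficiently large given $d$. For every distribution on $m\times n$ matrices, there is an unconstrained problem of rank $d$ on which the sketch is $\varepsilon$-accurate with probability at most $\eta$.
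\end{proposition}

\subsection{$\ell_1$-constrained least squares}

Let $\cC$ be an $\ell_1$-ball, and let $x^*$ be an $s$-sparse point of its boundary. Write $A_j$ for the columns of $A$, and put $\gamma_s^-(A)=\min\{\|Az\|_2^2:\|z\|_2=1,\ \|z\|_1\le2\sqrt s\}$. The proof of Corollary~3 in~\cite{PW} shows that $\W^2(A\cK)\le36\,s\log(d)\max_j\|A_j\|_2^2/\gamma_s^-(A)$. Theorem~\ref{thm:main} with $\eta=1/2$ then gives the following.

\begin{corollary}[Lasso]
The sketch~\eqref{eq:sketch} is $\varepsilon$-accurate with probability at least $1-\zeta-c_1e^{-c_2m\varepsilon}$ whenever
\[
m\ge\frac C\varepsilon\,\frac{\max_j\|A_j\|_2^2}{\gamma_s^-(A)}\;s\log d .
\]
\end{corollary}

\noindent The ROS bound in~\cite{PW} that is linear in $s$ carries an additional factor $\varepsilon^{-1}\log^4n$, and involves the square of a restricted condition number.

\subsection{Compressed sensing and finite point sets}

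\begin{corollary}\label{cor:cs}
The sketch~\eqref{eq:sketch} has the following properties.
\begin{enumerate}
\item[(a)] Let $\cK$ be the tangent cone of a convex set $\cC\subseteq\R^n$ at $\bar x\in\cC$. If $m\ge(1+\eta)\W^2(\cK\cap\Sph n)$, then with probability at least $1-\zeta-c_1e^{-c_2\eta^8m}$, the only $x\in\cC$ with $Sx=S\bar x$ is $\bar x$.
\item[(b)] Take $\eta=1/2$. If $m\ge C\delta^{-2}s\log(en/s)$, then with probability at least $1-\zeta-c_1e^{-c_2m\delta^2}$, the norms of all $s$-sparse vectors are preserved within a factor $1\pm\delta$. The same holds for the pairwise distances of $p$ given points if $m\ge C\delta^{-2}\log p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is Theorem~\ref{thm:embed} with $\delta=1$. For part (b), the $s$-sparse unit vectors have squared width $O(s\log(en/s))$, and the normalized differences of $p$ points have squared width $O(\log p)$.
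\end{proof}

Part (a) reaches, up to the factor $1+\eta$, the phase transition for Gaussian measurements~\cite{ALMT}. Part (b) holds in near-linear time for all $s$ and $p$, and in time $O(n\log n)$ as long as $m\le n/\log^Cn$. It thus removes the square-root restriction in~\cite{AL,AR,Jain}.

\section{Proofs of main results}\label{sec:proofs}

We use Gaussian concentration, Sudakov's minoration, and concentration for convex Lipschitz functions of random signs in their standard forms~\cite{Led,LT}.

\subsection{Main argument}

For Theorem~\ref{thm:main}, put $T=A\cK\cap\Sph n$ and $k=m\varepsilon/(1+\varepsilon)$. For Theorem~\ref{thm:embed}, put $k=m\delta^2$. In both cases we may assume that $T$ is nonempty and that
\begin{equation}\label{eq:standing}
\W^2(T)\le\frac k{1+\eta},\qquad C_0\eta^{-8}\le k\le m,
\end{equation}
where $C_0$ is a large universal constant. Indeed, for smaller $k$ the probability bounds are vacuous once $c_1$ is large. Write
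\[
\kappa=\sqrt{k/m},\qquad\kappa_1=(1-\eta/8)\kappa .
\]
Let $G\in\R^{m\times N}$ have independent $N(0,1)$ entries, and let $\Gamma=G/\sqrt m$.

The first stage preserves inner products, and it barely increases the width.

\begin{proposition}[First stage]\label{prop:first}
Assume~\eqref{eq:standing}, and fix $r\in\Sph n$. With probability at least $1-\zeta/2-Ce^{-c\eta^2k}$,
\begin{enumerate}
\item[(a)] $|\ip{\Phi v}{\Phi v'}-\ip v{v'}|\le\nu\kappa$ for all $v,v'\in T\cup\{r\}$, and
\item[(b)] $\W(\Phi T)\le(1-\eta/4)\sqrt k$.
\end{enumerate}
\end{proposition}

The second stage can be exchanged for a dense Gaussian matrix, at the price of an error much smaller than the natural distortion $\kappa$.

\begin{proposition}[Gaussian comparison]\label{prop:compare}
Let $1\le k\le m$, and let $\cY\subseteq\R^N$ satisfy $\sup_{v\in\cY}\|v\|_2\le4$ and $\W(\cY)\le4\sqrt k$. Given a nonempty set $\cP\subseteq\cY\times\cY$ and a bounded function $\psi$ on $\cP$, define
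\[
F(Z)=\sup_{(v,v')\in\cP}\big\{\ip{Zv}{Zv'}+\psi(v,v')\big\},\qquad Z\in\R^{m\times N}.
\]
Then for every $t\in\R$,
\[
\Prob[F(\Psi)>t+\nu\kappa]\le\Prob[F(\Gamma)>t]+\zeta/4,
\]
and the same inequality holds with $\Psi$ and $\Gamma$ interchanged.
\end{proposition}

Since $\W(\cY\cup-\cY)=\W(\cY)$, the proposition also applies with $-\ip{Zv}{Zv'}$ in place of $\ip{Zv}{Zv'}$. The two propositions are proved in Appendix~\ref{app:first} and Section~\ref{sec:compare}. For the rest of this section, we condition on a matrix $\Phi$ satisfying (a) and (b). Each argument uses Proposition~\ref{prop:compare} twice, which accounts for the remaining $\zeta/2$ of the failure probability.

\subsection{Proof of Theorem~\ref{thm:embed}}

Gordon's theorem~\cite{Gor} states that for $T'\subseteq\Sph N$, with probability at least $1-2e^{-t^2/2}$,
\[
\sup_{u\in T'}\big|\|Gu\|_2-\sqrt m\big|\le\W(T')+1+t .
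\]
Take $T'=\{\Phi v/\|\Phi v\|_2:v\in T\}$, whose width is at most $(1-\eta/5)\sqrt k$ by (a) and (b), and take $t=\eta\sqrt k/40\ge1$. Using (a) to undo the normalization, we find that $|\|\Gamma\Phi v\|_2-1|\le\kappa_1$ for all $v\in T$, with probability at least $1-2e^{-c\eta^2k}$.

Now apply Proposition~\ref{prop:compare} to $\sup_{v\in T}\pm\|Z\Phi v\|_2^2$. With the required probability,
\begin{equation}\label{eq:twosided}
(1-\kappa_1)^2-\nu\kappa\le\|Sv\|_2^2\le(1+\kappa_1)^2+\nu\kappa\qquad\text{for all }v\in T.
\end{equation}
Both $(1-\kappa_1)^2-(1-\kappa)^2$ and $(1+\kappa)^2-(1+\kappa_1)^2$ are at least $\eta^2\kappa/64>\nu\kappa$. Since $\kappa=\delta$, the theorem follows.

\subsection{Proof of Theorem~\ref{thm:main}}

Let $r=Ax^*-y$. If $r=0$, then $SA(\widehat x-x^*)=0$, and Theorem~\ref{thm:embed} with $\delta=\kappa$ forces $f(\widehat x)=0$. Otherwise, rescale the data so that $\|r\|_2=1$, and use this $r$ in Proposition~\ref{prop:first}. The residuals form a convex set $\cR=\{Ax-y:x\in\cC\}$. By the optimality of $x^*$, each $p\in\cR$ other than $r$ has the form
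\begin{equation}\label{eq:ray}
p=r+tv,\qquad t>0,\quad v\in T,\quad\alpha:=\ip rv\ge0 .
\end{equation}
We must show that $\widehat p=A\widehat x-y$ satisfies $\|\widehat p\|_2^2\le1+\varepsilon$. The argument depends on the size of $\kappa$.

\subsubsection{High accuracy: $\kappa\le\eta/32$}

Here a deterministic bound suffices. It refines Lemma~1 of~\cite{PW}, in which the analogous ratio $Z_2/Z_1$ enters to first order. Define
\[
Z_1=\min\Big\{1,\inf_{v\in T}\|Sv\|_2^2\Big\},\qquad
Z_2=\sup_{v\in T}\big\{\ip rv-\ip{Sr}{Sv}\big\}.
\]

\begin{lemma}\label{lem:det}
For any matrix $S$ with $Z_1>0$, we have $\|\widehat p\|_2^2\le1+(Z_2/Z_1)^2$.
\end{lemma}

\begin{proof}
If $\widehat p\ne r$, write it as in~\eqref{eq:ray}. Optimality for the sketched program gives $\ip{S\widehat p}{Sv}\le0$, and hence $tZ_1\le-\ip{Sr}{Sv}\le Z_2-\alpha$. Since $Z_1\le1$, it follows that $t+\alpha\le Z_2/Z_1$. Finally, $\|\widehat p\|_2^2-1=t^2+2t\alpha\le(t+\alpha)^2$.
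\end{proof}

The lower bound in~\eqref{eq:twosided} gives $Z_1\ge(1-\kappa)^2\ge1-\eta/16$. To bound $Z_2$, put $a=\Phi r$ and $\bar a=a/\|a\|_2$. For $u\in\Phi T$, let $u_\perp$ be the component of $u$ orthogonal to $a$. Then
\[
\ip{Ga}{Gu}-m\ip au=\ip au\big(\|G\bar a\|_2^2-m\big)+\ip{Ga}{Gu_\perp}.
\]
Given $G\bar a$, the last term is distributed, as a process in $u$, like $\|Ga\|_2\ip h{u_\perp}$. By Jensen's inequality, $\E\sup_u|\ip h{u_\perp}|\le\W(\Phi T)$. Take $t=\eta\sqrt k/100$. With probability at least $1-Ce^{-ct^2}$, we have both $|\|G\bar a\|_2^2-m|\le t\sqrt m$ and $\sup_u|\ip h{u_\perp}|\le\W(\Phi T)+t$. In that case,
\[
\sup_{u\in\Phi T}\big|\ip{\Gamma a}{\Gamma u}-\ip au\big|
\le\frac{\eta\kappa}{50}+(1+\nu)\Big(1+\frac\eta{100}\Big)\Big(1-\frac\eta4+\frac\eta{100}\Big)\kappa
\le\Big(1-\frac\eta6\Big)\kappa .
\]
Apply Proposition~\ref{prop:compare} to $\sup_u\{\ip au-\ip{Za}{Zu}\}$, and then use (a). This gives $Z_2\le(1-\eta/6)\kappa+2\nu\kappa\le\kappa_1$. Thus $(Z_2/Z_1)^2\le\kappa^2\le\varepsilon$, as required.

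\subsubsection{Moderate accuracy: $\kappa>\eta/32$}

Let $\rho=\sqrt{1+\varepsilon}=(1-\kappa^2)^{-1/2}\le2$, and define
\[
\cR_0=\{p\in\cR:\|p\|_2\le\rho\},\qquad\cR_1=\{p\in\cR:\|p\|_2=\rho\}.
\]
If $\cR_1$ is empty, then $\cR=\cR_0$ by convexity, and we are done. Otherwise it suffices to prove that
\begin{equation}\label{eq:goal}
\inf_{p\in\cR_0}\|Sp\|_2<\inf_{p\in\cR_1}\|Sp\|_2 .
\end{equation}
Indeed, suppose that $\|\widehat p\|_2>\rho$. The segment from any $p\in\cR_0$ to $\widehat p$ then meets $\cR_1$ at a point whose sketched norm is at most $\|Sp\|_2$, contradicting~\eqref{eq:goal}.

For the Gaussian matrix, we follow the method of Oymak et al.~\cite{OTH}. We use this case of the convex Gaussian min-max theorem~\cite[Theorem 3]{TOH}. For a nonempty bounded set $\cY\subseteq\R^N$ and independent $h\in\R^N$ and $h'\in\R^m$, let $\omega(\cY)=\inf_{z\in\cY}(\|h'\|_2\|z\|_2-\ip hz)_+$. Then
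\begin{equation}\label{eq:cgmt}
\Prob\big[\inf_{\cY}\|Gz\|_2<t\big]\le2\Prob[\omega(\cY)\le t],\qquad
\Prob\big[\inf_{\cY}\|Gz\|_2>t\big]\le2\Prob[\omega(\cY)\ge t],
\end{equation}
where the second inequality requires $\cY$ to be convex. For $i=0,1$, define
\[
\phi_i(h)=\inf_{p\in\cR_i}\Big\{\|p\|_2-\frac{\ip h{\Phi p}}{\sqrt m}\Big\},\qquad
\mu_i=\E\phi_i(h),\qquad
w(h)=\sup_{v\in T}\frac{|\ip h{\Phi v}|}{\sqrt m}.
\]
By (b), we have $\E w(h)\le(1-\eta/4)\kappa$.

We first separate $\mu_1$ from $\mu_0$. Along a ray~\eqref{eq:ray},
\[
\frac{d}{dt}\|r+tv\|_2=\frac{\alpha+t}{\|r+tv\|_2}\ge\sqrt{1-\|r+tv\|_2^{-2}} .
\]
This derivative is at least $\kappa_1$ once the norm exceeds $\rho_1=(1-\kappa_1^2)^{-1/2}$. Starting from $p\in\cR_1$ and moving towards $r$, we therefore reach norm $\rho_1$ within distance $(\rho-\rho_1)/\kappa_1$. Consequently,
\[
\phi_1(h)-\phi_0(h)\ge(\rho-\rho_1)\big(1-w(h)/\kappa_1\big)\qquad\text{for every }h.
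\]
Since $\rho-\rho_1\ge(\kappa^2-\kappa_1^2)/2\ge\eta\kappa^2/16$, taking expectations gives
\[
\mu_1-\mu_0\ge\gamma:=\eta^2\kappa^2/128 .
\]
Points of $\cR_0$ have $t\le\sqrt\varepsilon$ in~\eqref{eq:ray}, so that $\mu_1\ge\rho-\sqrt\varepsilon\,\kappa=1/\rho\ge1/2$. Hence $(\mu_0)_+\le\mu_1-\gamma$. Also $\nu\le\gamma/200$, because $\kappa>\eta/32$ and $c_*$ is small.

By (a), every $p\in\cR_0$ satisfies $|\|\Phi p\|_2-\|p\|_2|\le8\nu$ and $\|\Phi p\|_2\le3$. Thus $\phi_i$ is $3/\sqrt m$-Lipschitz, and
\[
\big|\omega(\Phi\cR_i)/\sqrt m-\phi_i(h)_+\big|\le8\nu+3\big|\|h'\|_2/\sqrt m-1\big| .
\]
Gaussian concentration and~\eqref{eq:cgmt} now show that, with probability at least $1-Ce^{-c\gamma^2m}$,
\[
\inf_{\cR_1}\|\Gamma\Phi p\|_2\ge\mu_1-\gamma/4,\qquad
\inf_{\cR_0}\|\Gamma\Phi p\|_2\le\mu_1-3\gamma/4 .
\]
Here $\gamma^2m\ge c\eta^6k$, and the squares of the two thresholds differ by at least $\gamma/4>3\nu$.

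Finally, $\W(\Phi\cR_0)\le\|\Phi r\|_2+\sqrt3\,\W(\Phi T)\le4\sqrt k$. We may thus apply Proposition~\ref{prop:compare} to $\sup_{p\in\cR_i}-\|Z\Phi p\|_2^2$, as stated for $i=1$ and with the matrices interchanged for $i=0$. With the required probability,
\[
\inf_{\cR_1}\|Sp\|_2^2\ge(\mu_1-\gamma/4)^2-\nu>(\mu_1-3\gamma/4)^2+2\nu\ge\inf_{\cR_0}\|Sp\|_2^2,
\]
which proves~\eqref{eq:goal}.

\section{Comparison with a dense Gaussian matrix}\label{sec:compare}

This section proves Proposition~\ref{prop:compare}. Given $(D_1,D_2,\Pi)$, the matrix $\Psi$ is Gaussian, but its covariance has rank at most $M$, whereas that of $\Gamma$ has rank $mN$. The two covariances therefore need not be close as operators. We show instead that they are close on each pair of increments in a chaining tree for $\cY$. This suffices because every point of $\cY$ involves only logarithmically many increments.

Put $\Lambda=\log(M/\zeta)$ and $\theta=\sqrt{N/M}$. In this section, $a\lesssim b$ means that $a\le C\Lambda^Cb$, with $C$ independent of $c_*$ and $C_*$. An event is \emph{typical} if it fails with probability at most $Ce^{-\Lambda}=C\zeta/M$. After dividing $\cY$ by $4$ and $\psi$ by $16$, we may assume that $\cY$ lies in the unit ball and that $\W(\cY)\le\sqrt k$. By~\eqref{eq:dims}, it is enough to prove the proposition with a shift $\lesssim\sqrt\theta\,\kappa$ in place of $\nu\kappa$, and with $Ce^{-\Lambda}$ in place of $\zeta/4$.

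\subsection{Reduction to a tree}

For $j=0,\dots,J=\log_2M$, choose a maximal $2^{-j}$-separated subset of $\cY$, and call its points the \emph{nodes} of level $j$. Nodes at different levels are regarded as distinct. The parent of a node is a nearest node of the previous level, or the origin if $j=0$. For a node $e$ of level $j$, define
\[
b_e=2^{1-j},\qquad x_e=\frac{e-\operatorname{parent}(e)}{b_e},\qquad k_e=\min\{N,\lceil4^jk\rceil\}.
\]
Then $\|x_e\|_2\le1$ and
\begin{equation}\label{eq:weights}
b_e\sqrt{k_e}\le3\sqrt k .
\end{equation}
Each $v\in\cY$ is within $1/M$ of a chosen node $\bar v$ of level $J$. For a family $Z=(Z_e)$ of vectors indexed by the nodes, write $Z(v)=\sum_eb_eZ_e$, where the sum is over the $J+1$ nodes on the path to $\bar v$. In particular, $x(v)=\bar v$.

By Sudakov's minoration and the volume bound, the number of nodes at levels up to that of $e$ is at most $\exp(C\Lambda k_e)$. Put $k_{ee'}=\max\{k_e,k_{e'}\}$. We repeatedly use the resulting union bound: if an estimate for the pair $(e,e')$ fails with probability at most $\exp(-C'\Lambda k_{ee'})$, with $C'$ a large constant, then typically it holds for all pairs at once.

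\subsection{Flattening the increments}

The next lemma splits each increment into a flat part and a small sparse part. Arguments of this kind appear in the work of Krahmer and Ward~\cite{KW} and Dirksen et al.~\cite{DMS}.

\begin{lemma}\label{lem:flat}
Typically over $(D_1,D_2)$, the following hold.
\begin{enumerate}
\item[(i)] For every $s$, each submatrix of $B$ with at most $s$ rows and $s$ columns has operator norm $\lesssim\sqrt{s/M}$.
\item[(ii)] For every node $e$, we can write $VD_2x_e=x_e^\flat+x_e^\sharp$, where $x_e^\sharp$ is $k_e$-sparse and
\[
\|x_e^\sharp\|_2\lesssim\sqrt{k_e/M},\qquad\|x_e^\flat\|_\infty\lesssim1/\sqrt M,\qquad\|x_e^\flat\|_2\le1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Rudelson and Vershynin~\cite[Section 3]{RV} prove that, for $z_1,\dots,z_M\in[-1,1]^M$ and independent uniform signs $\tau_l$,
\[
\E\max_{|I|\le s}\Big\|\sum_l\tau_l(z_lz_l^T)_{I\times I}\Big\|_\op
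\le C\sqrt s\,\log^2(M)\max_{|I|\le s}\Big\|\sum_l(z_lz_l^T)_{I\times I}\Big\|_\op^{1/2}.
\]
Applied to the rows of $\sqrt MH$, this gives $\E\max_{|I|\le s}\|B_{I\times I}\|_\op\lesssim\sqrt{s/M}$. This maximum is a convex function of the diagonal of $D_1$. It is $\sqrt{s/M}$-Lipschitz, since $\|Hu\|_\infty\le\sqrt{s/M}$ for every $s$-sparse unit vector $u$. Concentration and a union bound over $s$ prove (i) for principal submatrices. Any other submatrix lies in a principal one of at most twice the order.

Part (i) has the following consequence.
\begin{quote}
$(*)$ If $u$ is an $s$-sparse unit vector, then the $s$ entries of $Bu$ of largest magnitude have Euclidean norm $\lesssim\sqrt{s/M}$. Hence every other entry has magnitude $\lesssim1/\sqrt M$.
\end{quote}
Fix $D_1$ satisfying (i), a node $e$, and a $k_e$-sparse unit vector $u\in\R^M$. Since $B$ is symmetric,
\[
\ip u{VD_2x_e}=\sum_{i\le N}(D_2)_{ii}(x_e)_i(Bu)_i .
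\]
By $(*)$ and the Cauchy--Schwarz inequality, the $k_e$ largest entries of $Bu$ contribute $\lesssim\sqrt{k_e/M}$. The other terms form a Rademacher sum of variance $\lesssim1/M$. By Hoeffding's inequality, its magnitude is $\lesssim\sqrt{k_e/M}$ except with probability $\exp(-C'\Lambda k_e)$.

Take a union bound over the nodes and over $1/2$-nets of the unit spheres of all supports, which have at most $(5M)^{k_e}$ points in total. Typically, for every $e$, the $k_e$ largest entries of $VD_2x_e$ then have norm $\lesssim\sqrt{k_e/M}$. Let $x_e^\sharp$ consist of these entries.
\end{proof}

\subsection{Matching the covariances}

Fix $(D_1,D_2)$ as in Lemma~\ref{lem:flat}, and define vectors in $\R^m$ by
\begin{equation}\label{eq:XY}
X_e=\sqrt M\,U^T\diag(g)\,\Pi x_e^\flat,\qquad Y_e=Gx_e .
\end{equation}
Given $\Pi$, both families are centered Gaussian, and $\cov(Y_e,Y_{e'})=\ip{x_e}{x_{e'}}I_m$. Write $\Sigma_{ee'}=\cov(X_e,X_{e'}\mid\Pi)$. Chiclana~\cite{Chi} likewise uses a random permutation to control the norm and trace of a conditional covariance.

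\begin{lemma}\label{lem:cov}
Typically over $\Pi$, all pairs of nodes satisfy
\[
\big\|\Sigma_{ee'}-\ip{x_e}{x_{e'}}I_m\big\|_\op\lesssim\theta,\qquad
\big|\tr\Sigma_{ee'}-m\ip{x_e}{x_{e'}}\big|\lesssim\theta\sqrt{mk_{ee'}} .
\]
\end{lemma}

\begin{proof}
For $a,z\in\R^M$, composing $\Pi$ with a transposition changes $\ip z{\Pi a}$ by at most $4\|a\|_\infty\|z\|_\infty$. Azuma's inequality therefore gives
\begin{equation}\label{eq:perm}
\Prob\Big[\Big|\ip z{\Pi a}-\frac1M\sum_lz_l\sum_la_l\Big|>t\sqrt M\|a\|_\infty\|z\|_\infty\Big]\le2e^{-t^2/32}.
\end{equation}
Let $a$ be the entrywise product of $x_e^\flat$ and $x_{e'}^\flat$. Then $\Sigma_{ee'}=MU^T\diag(\Pi a)U$ is symmetric, and
\begin{equation}\label{eq:a}
\|a\|_\infty\lesssim\frac1M,\qquad
\Big|\sum_la_l-\ip{x_e}{x_{e'}}\Big|\le\|x_e^\sharp\|_2+\|x_{e'}^\sharp\|_2\lesssim\sqrt{k_{ee'}/M}\le\theta .
\end{equation}

Fix a unit vector $u\in\R^m$. Set $z_l=0$ on the $m$ largest entries of $Uu$, and $z_l=M(Uu)_l^2$ elsewhere. By $(*)$,
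\[
\|z\|_\infty\lesssim1,\qquad\Big|\frac1M\sum_lz_l-1\Big|\lesssim\frac mM,\qquad
\big|u^T\Sigma_{ee'}u-\ip z{\Pi a}\big|\lesssim\frac mM .
\]
Together with~\eqref{eq:a}, inequality~\eqref{eq:perm} with $t^2=C\Lambda N$ gives $|u^T\Sigma_{ee'}u-\ip{x_e}{x_{e'}}|\lesssim\theta$. Typically this holds for all pairs of nodes and all $u$ in a $1/4$-net of $\Sph m$ of size at most $9^m$. The first claim follows.

For the trace, let $z_l$ be $M$ times the squared norm of row $l$ of $U$. Then $\tr\Sigma_{ee'}=\ip z{\Pi a}$ and $\sum_lz_l=mM$, and $\|z\|_\infty\lesssim m$ by Lemma~\ref{lem:flat}(i). Using~\eqref{eq:a} and~\eqref{eq:perm} with $t^2=C\Lambda k_{ee'}$, the error is $\lesssim m\sqrt{k_{ee'}/M}\le\theta\sqrt{mk_{ee'}}$.
\end{proof}

\subsection{Interpolation on the tree}

Let $a$ range over the finitely many pairs $(\bar v,\bar v')$ with $(v,v')\in\cP$. Given real numbers $\psi_a$ and a centered Gaussian family $Z=(Z_e)$ of vectors in $\R^m$, define
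\[
q_a(Z)=\frac{\ip{Z(v)}{Z(v')}}{\sqrt m},\qquad
\cF(Z)=\max_a\big\{q_a(Z)-\E q_a(Z)+\psi_a\big\}.
\]

We first record a size estimate. Suppose that $\cov(Z_e)\preceq3I_m$ for all $e$, and let
\[
\Xi=\max_e\frac{\|Z_e\|_2}{\sqrt m+\sqrt{\Lambda k_e}}.
\]
Gaussian concentration, the count of nodes and~\eqref{eq:weights} give
\begin{equation}\label{eq:Xi}
\Prob[\Xi^2>t]\le e^{-ct}\quad\text{for }t\ge C,\qquad\text{and}\qquad
\max_v\|Z(v)\|_2\lesssim\Xi\sqrt m .
\end{equation}

\begin{lemma}\label{lem:interp}
Let $X$ and $Y$ be any centered Gaussian families with $\cov(X_e),\cov(Y_e)\preceq2I_m$ and
\[
\|\cov(X_e,X_{e'})-\cov(Y_e,Y_{e'})\|_\op\le\frac{\sigma^2}{4(J+1)}\qquad\text{for all }e,e',
\]
where $0<\sigma\le1$. Then there is a number $t_0\lesssim\sigma\sqrt k$ such that, for all $t$,
\[
\Prob[\cF(X)>t+t_0]\le\Prob[\cF(Y)>t]+Ce^{-\Lambda}.
\]
\end{lemma}

\begin{proof}
We use Slepian's interpolation with a soft maximum, as in Chatterjee~\cite{Cha}. A small amount of noise at every node gives the main error term a favorable sign.

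\emph{Step 1: adding noise.} Take $X$ and $Y$ independent. Let $Y_e^+=Y_e+\sigma h_e$, where the $h_e$ are further independent standard Gaussian vectors. Regard each family as one long vector, and put $\Delta_0=\cov(X)-\cov(Y)$ and $\Delta=\cov(X)-\cov(Y^+)=\Delta_0-\sigma^2I$. If $z$ and $z'$ are each supported on at most $4(J+1)$ nodes, then
\[
|z^T\Delta_0z'|\le\frac{\sigma^2}{4(J+1)}\sum_e\|z_e\|_2\sum_e\|z'_e\|_2\le\sigma^2\|z\|_2\|z'\|_2 .
\]
Each gradient $\nabla q_a$ is supported on at most $2(J+1)$ nodes. With $R=\max_a\|\nabla q_a\|_2^2$, we conclude that at every point
\begin{equation}\label{eq:sign}
(\nabla q_a-\nabla q_{a'})^T\Delta(\nabla q_a-\nabla q_{a'})\le0,\qquad
|\nabla q_a^T\Delta\nabla q_{a'}|\le2\sigma^2R .
\end{equation}

\emph{Step 2: interpolating.} For $\lambda\in[0,1]$, let $Z^\lambda=\sqrt\lambda X+\sqrt{1-\lambda}\,Y^+$. We have $R(Z)\le(C/m)\max_v\|Z(v)\|_2^2$. Integrating the tail in~\eqref{eq:Xi}, we find a number $R_0\lesssim1$ such that $\E(R(Z^\lambda)-R_0)_+\le e^{-\Lambda}$ for all $\lambda$.

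Let $\chi(u)=1/(1+e^{-u/\sigma})$, so that $0<\chi'\le1/\sigma$ and $|\chi''|\le\chi'/\sigma$. For $\beta>0$, define
\begin{align*}
F_\lambda(z)&=\frac1\beta\log\sum_a\exp\big(\beta\{q_a(z)-\E q_a(Z^\lambda)+\psi_a\}\big),\\
\varphi(\lambda)&=\E\,\chi\big(F_\lambda(Z^\lambda)-t-\lambda\sigma R_0\big).
\end{align*}
Let $p_a$ be the terms of the sum, normalized to add up to one. Then
\begin{gather*}
\nabla F_\lambda=\sum_ap_a\nabla q_a,\qquad
\partial_\lambda F_\lambda=-\frac12\sum_ap_a\tr(\Delta\nabla^2q_a),\\
\nabla^2F_\lambda=\sum_ap_a\nabla^2q_a+\frac\beta2\sum_{a,a'}p_ap_{a'}(\nabla q_a-\nabla q_{a'})(\nabla q_a-\nabla q_{a'})^T .
\end{gather*}
For a smooth function $\Theta$ whose derivatives grow polynomially, Gaussian integration by parts gives $\frac d{d\lambda}\E\Theta(Z^\lambda)=\frac12\E\tr(\Delta\nabla^2\Theta(Z^\lambda))$. When we differentiate $\varphi$, the terms containing $\nabla^2q_a$ cancel, leaving
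\begin{align*}
\varphi'(\lambda)
&=\E\Big[\frac{\beta\chi'}4\sum_{a,a'}p_ap_{a'}(\nabla q_a-\nabla q_{a'})^T\Delta(\nabla q_a-\nabla q_{a'})
+\frac{\chi''}2\nabla F_\lambda^T\Delta\nabla F_\lambda-\sigma R_0\chi'\Big]\\
&\le\E\big[\sigma\chi'\cdot(R-R_0)\big]\le e^{-\Lambda},
\end{align*}
by~\eqref{eq:sign}. Integrating over $\lambda$ and letting $\beta\to\infty$ yields
\[
\E\chi(\cF(X)-t-\sigma R_0)\le\E\chi(\cF(Y^+)-t)+e^{-\Lambda}.
\]
Now $\chi(u)\le e^{-\Lambda}$ for $u\le-\sigma\Lambda$, and $\chi(u)\ge1-e^{-\Lambda}$ for $u\ge\sigma\Lambda$. Hence, for all $t$,
\begin{equation}\label{eq:noisy}
\Prob[\cF(X)>t+\sigma(R_0+2\Lambda)]\le\Prob[\cF(Y^+)>t]+3e^{-\Lambda}.
\end{equation}

\emph{Step 3: removing the noise.} Consider nodes with $k_e\le k_{e'}$. We claim that typically, for all such pairs,
\begin{equation}\label{eq:cross}
|\ip{Y_e}{h_{e'}}|+|\ip{h_e}{Y_{e'}}|+|\ip{h_e}{h_{e'}}-m\mathbf 1_{e=e'}|\lesssim(\sqrt m+\sqrt{k_e})\sqrt{k_{e'}} .
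\end{equation}
For an inner product of two independent vectors, condition on the one indexed by $e$. Its norm is typically $\lesssim\sqrt m+\sqrt{k_e}$ by~\eqref{eq:Xi}, and the Gaussian tail bound applies to the other vector. For $\|h_e\|_2^2-m$, use the $\chi^2$ tail bound. The union bound over pairs then proves the claim.

By~\eqref{eq:weights} and $k\le m$, the right side of~\eqref{eq:cross} multiplied by $b_eb_{e'}$ is at most $C\sqrt{mk}$. Each $q_a$ involves $(J+1)^2$ pairs of nodes. Expanding $q_a(Y^+)$, we conclude that typically $|\cF(Y^+)-\cF(Y)|\lesssim\sigma\sqrt k$. Together with~\eqref{eq:noisy}, this proves the lemma.
\end{proof}

\subsection{Completing the proof of Proposition~\ref{prop:compare}}

Fix $(D_1,D_2,\Pi)$ as in Lemmas~\ref{lem:flat} and~\ref{lem:cov}. For $C_*$ large, the families~\eqref{eq:XY} satisfy the hypotheses of Lemma~\ref{lem:interp}, in either order, with $\sigma\lesssim\sqrt\theta$. It remains to relate $\cF$ to $F$.

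Typically $\|g\|_\infty\lesssim1$ and $\|G\|_\op\lesssim\sqrt N$. The vector $\diag(g)\Pi x_e^\sharp$ is $N$-sparse, so Lemma~\ref{lem:flat} gives
\[
\|\sqrt m\,\Psi x_e-X_e\|_2=\sqrt M\,\|U^T\diag(g)\Pi x_e^\sharp\|_2\lesssim\sqrt M\,\theta\sqrt{k_e/M}=\theta\sqrt{k_e}.
\]
Also $\|\sqrt m\,\Psi\|_\op\lesssim\sqrt M$ and $\|v-\bar v\|_2\le1/M$. Summing along paths and using~\eqref{eq:weights}, we obtain
\begin{equation}\label{eq:approx}
\|\sqrt m\,\Psi v-X(v)\|_2+\|Gv-Y(v)\|_2\lesssim\theta\sqrt k\qquad\text{for all }v\in\cY.
\end{equation}
By~\eqref{eq:Xi}, typically all the vectors $X(v)$ and $Y(v)$ have norm $\lesssim\sqrt m$. The trace bound in Lemma~\ref{lem:cov} and~\eqref{eq:weights} give $|\E q_a(X)-\E q_a(Y)|\lesssim\theta\sqrt k$. Now choose
\[
\psi_a=\E q_a(Y)+\sqrt m\,\sup\{\psi(v,v'):(v,v')\in\cP,\ (\bar v,\bar v')=a\}.
\]
Combining these estimates with~\eqref{eq:approx}, we find that typically
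\[
|\cF(X)-\sqrt m\,F(\Psi)|+|\cF(Y)-\sqrt m\,F(\Gamma)|\lesssim\theta\sqrt k .
\]
Lemma~\ref{lem:interp} now yields both inequalities of the proposition, with a shift $\lesssim\sqrt\theta\sqrt{k/m}$ and an additive error $Ce^{-\Lambda}$. Averaging over $(D_1,D_2,\Pi)$ completes the proof.

\section{Discussion}\label{sec:discussion}

A least-squares problem over any convex set can be sketched in near-linear time to $(1+o(1))(1+1/\varepsilon)\W^2$ rows, and in the worst case no data-independent sketch does better. Three limitations should be noted. First, the power of $L/\eta$ in the second term of~\eqref{eq:time} is large and has not been optimized, so we make no claim about speed at moderate dimensions. Second, Proposition~\ref{prop:lower} is a worst-case statement, and particular programs may need fewer rows. Third, the proof uses both the permutations and the Gaussian diagonal. It leaves open the question of Sun and Xu~\cite{SX} for products of Hadamard and sign matrices alone.

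\appendix

\section{Proof of Proposition~\ref{prop:first}}\label{app:first}

\subsection{Inner products}

We use Theorem~3.3 of Oymak et al.~\cite{ORS}. Let $D$ be a diagonal matrix of uniform signs, let $\cY\subseteq\R^{\bar n}$ have radius $R=\sup_{x\in\cY}\|x\|_2$, and let $\delta'\in(0,1)$. If
\[
N\ge C(1+t)^2\log^4(\bar n)\max\{1,\W^2(\cY)/R^2\}/\delta'^2,
\]
then with probability at least $1-2e^{-t}$, the matrix $\sqrt{\bar n/N}PHD$ changes each squared norm on $\cY$ by at most $\delta'R^2$.

Write $Q$ as $D$ times a permutation matrix, and condition on the permutation. Apply the theorem to the permuted copy of $\{v\pm v':v,v'\in T\cup\{r\}\}$, which has radius $2$ and width at most $4\sqrt k$. By~\eqref{eq:dims}, we may take $\delta'=\nu\kappa/2$ and $t=\log(8/\zeta)$. Polarization gives (a) with probability at least $1-\zeta/4$.

\subsection{Weakly correlated Gaussian vectors}

Part (b) does not follow from (a), since the width also depends on distances much smaller than $\nu\kappa$. It relies on the permutation in $Q$, through the following lemma.

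\begin{lemma}\label{lem:sym}
Let $\|\cdot\|$ be a seminorm on $\R^n$, $n\ge3$, that is invariant under signed permutations and is at most $1$ on the coordinate vectors. Let $0<s\le c$. Let $\xi$ be a centered Gaussian vector with unit variances and with correlations at most $\varrho=s^3/\log^2n$ in absolute value. Then
\[
\E\|\xi\|\le(1+Cs)\,\E\|h\|+Cs^{-3}.
\]
\end{lemma}

\begin{proof}
Let $p(t)=\Prob[|h_1|\ge t]$. Then $p(t)\le e^{-t^2/2}$, and log-concavity gives $p(t+u)\le e^{-u/2}p(t)$ for $t,u\ge0$. Put $p_i=p(is)$, and let $I$ be the number of integers $i\ge1$ with $np_i\ge s^{-3}$. Thus $I\le\sqrt{2\log n}/s$.

Define a rounding map by $[x]_j=s\min\{\lfloor|x_j|/s\rfloor,I\}$, so that
\[
|x_j|\le[x]_j+s+(|x_j|-(I+1)s)_+ .
\]
The seminorm is monotone in the absolute values of the coordinates, and is bounded by the $\ell_1$-norm. Jensen's inequality gives $\|(1,\dots,1)\|\le2\E\|h\|$. Moreover, $\E\sum_j(|\xi_j|-(I+1)s)_+\le2np_{I+1}\le2s^{-3}$. Therefore
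\begin{equation}\label{eq:round}
\E\|\xi\|\le\E\|[\xi]\|+2s\,\E\|h\|+2s^{-3}.
\end{equation}
If $I=0$, we are done. Otherwise, let $n_i(x)=\#\{j:|x_j|\ge is\}$ and
\[
d(x)=\max_{1\le i\le I}\Big|\frac{n_i(x)}{np_i}-1\Big| .
\]
Gaussian hypercontractivity~\cite{Nel} gives, for $j\ne l$ and $i\le I$,
\[
\Prob[|\xi_j|\ge is,\ |\xi_l|\ge is]\le p_i^{2/(1+\varrho)}\le p_i^2\,n^{2\varrho}.
\]
Summing variances, we obtain
\[
\E d(\xi)^2\le\sum_{i=1}^I\Big(\frac1{np_i}+n^{2\varrho}-1\Big)\le s^3\sum_{i\ge0}e^{-is/2}+CI\varrho\log n\le Cs^2 .
\]
The same bound holds for $h$, which we take independent of $\xi$.

The sum of the $\ell$ largest entries of $[x]$ equals $s\sum_{i=1}^I\min\{\ell,n_i(x)\}$. Put $\lambda=(1-d(h))_+/(1+d(\xi))\le1$. Since $\lambda n_i(\xi)\le n_i(h)$ for $1\le i\le I$, the vector $\lambda[\xi]$ is weakly majorized by $[h]$. It therefore lies in the convex hull of the signed permutations of $[h]$, and so
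\[
(1-d(h))\,\|[\xi]\|\le(1+d(\xi))\,\|h\| .
\]
By independence, $(1-Cs)\E\|[\xi]\|\le(1+Cs)\E\|h\|$. Substituting into~\eqref{eq:round} proves the lemma.
\end{proof}

\subsection{The width of the image}

We may take $T$ closed. The columns $a_1,\dots,a_{\bar n}$ of $\Phi_0=\sqrt{\bar n/N}PH$ are unit vectors. For $i\ne j$, the inner product $\ip{a_i}{a_j}$ is an average of $N$ independent uniform signs. Let $s=c\eta$ with $c$ small. By Hoeffding's inequality and~\eqref{eq:dims}, with probability at least $1-\zeta/4$ we have $|\ip{a_i}{a_j}|\le s^3/\log^2\bar n$ for all $i\ne j$. Fix such a $P$.

The seminorm $\|x\|=\E_Q\sup_{v\in T}|\ip x{Qv}|$ and the vector $\xi=\Phi_0^Th'$ satisfy the hypotheses of Lemma~\ref{lem:sym}. Moreover, $\E\|h\|=\W(T)$ and $\E\|\xi\|=\E_Q\W(\Phi T)$. Since $(1+\eta)^{-1/2}\le1-0.29\eta$, conditions~\eqref{eq:standing} give
\begin{equation}\label{eq:meanwidth}
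\E_Q\W(\Phi T)\le(1+0.01\eta)\W(T)+C\eta^{-3}\le(1-0.27\eta)\sqrt k .
\end{equation}

For the deviation, we use a standard consequence of Talagrand's convex distance inequalities~\cite[Theorems 4.1.1 and 5.1]{Tal}. Let $\phi$ be a function on the discrete cube or the symmetric group, with the uniform measure. Suppose that for each $z$ there are weights $\alpha_j\ge0$ with $\sum_j\alpha_j^2\le1$ such that
\begin{equation}\label{eq:cert}
\phi(z)-\phi(z')\le2\sum_j\alpha_j\mathbf 1_{z_j\ne z'_j}\qquad\text{for all }z'.
\end{equation}
Then $\Prob[|\phi-\E\phi|>t]\le Ce^{-ct^2}$.

The columns of $\Phi$ are $\Phi_j=\tau_ja_{\pi(j)}$, with uniform signs $\tau$ and a uniform permutation $\pi$. Let $v(h)\in T$ be a measurable maximizer of $|\ip h{\Phi v}|$, and put $\alpha_j=(\E v_j(h)^2)^{1/2}$, so that $\sum_j\alpha_j^2=1$. If $\Phi'$ arises from another choice of $(\tau,\pi)$, then the Cauchy--Schwarz inequality gives
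\[
\W(\Phi T)-\W(\Phi'T)\le\sum_j\E\big[|v_j(h)|\,|\ip h{\Phi_j-\Phi'_j}|\big]\le2\sum_j\alpha_j\mathbf 1_{\Phi_j\ne\Phi'_j}.
\]
Thus~\eqref{eq:cert} holds for $\W(\Phi T)$ as a function of $\tau$, for each fixed $\pi$. It also holds for $\E_\tau\W(\Phi T)$ as a function of $\pi$, with weights $\E_\tau\alpha_j$. Applying the concentration bound twice, with $t=0.01\eta\sqrt k$, and using~\eqref{eq:meanwidth} proves (b).

\section{Proof of Proposition~\ref{prop:lower}}\label{app:lower}

Let $A$ and $y$ have independent $N(0,1)$ entries. By averaging, it suffices to show that every fixed $S$ is $\varepsilon$-accurate with probability at most $\eta$. If $\rank(S)<d$, the sketched minimizers form an unbounded set, and accuracy fails almost surely.

Otherwise, write $S=S'O$, where $O\in\R^{m\times n}$ has orthonormal rows. Almost surely $\widehat x=KOy$, where $K=(SA)^+S'$ is a left inverse of $OA$. Given $A$, the vector $\widehat x$ is centered Gaussian with covariance $KK^T\succeq((OA)^TOA)^{-1}$, by the Gauss--Markov theorem. By Anderson's inequality, $\|\widehat x\|_2^2$ stochastically dominates $h^T((OA)^TOA)^{-1}h$. The latter has the law of a ratio $\chi^2_d/\chi^2_{m-d+1}$ of independent variables. For large $d$ we have $m-d+1\le(1-\eta)d/\varepsilon$, and hence $\|\widehat x\|_2^2\ge(1+\eta)\varepsilon$ with probability at least $1-\eta/2$.

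As $n\to\infty$ with $d$ fixed, the Gram matrix of $[A\ y]/\sqrt n$ converges in probability to the identity. Thus $f(x)=(1+o(1))\,n\,(1+\|x\|_2^2)$ uniformly in $x$, with an error that does not depend on $S$. For large $n$, it follows that $f(\widehat x)>(1+\varepsilon)f(x^*)$ with probability at least $1-\eta$.

\begin{thebibliography}{99}\small
\bibitem{AL} N. Ailon and E. Liberty. Fast dimension reduction using Rademacher series on dual BCH codes. \emph{Discrete Comput. Geom.} 42, 2009.
\bibitem{AR} N. Ailon and H. Rauhut. Fast and RIP-optimal transforms. \emph{Discrete Comput. Geom.} 52, 2014.
\bibitem{ALMT} D. Amelunxen, M. Lotz, M. McCoy and J. Tropp. Living on the edge: phase transitions in convex programs with random data. \emph{Inf. Inference} 3, 2014.
\bibitem{BDN} J. Bourgain, S. Dirksen and J. Nelson. Toward a unified theory of sparse dimensionality reduction in Euclidean space. \emph{Geom. Funct. Anal.} 25, 2015.
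\bibitem{Cha} S. Chatterjee. An error bound in the Sudakov--Fernique inequality. Preprint, 2005.
\bibitem{CDDR} S. Chenakkod, M. Derezi\'nski, X. Dong and M. Rudelson. Optimal embedding dimension for sparse subspace embeddings. \emph{STOC}, 2024.
\bibitem{Chi} R. Chiclana. Randomly permuted orthogonal products and fast dimension reduction. arXiv:2608.18557, 2026.
\bibitem{Der} M. Derezi\'nski. Algorithmic Gaussianization through sketching: converting data into sub-gaussian random designs. arXiv:2206.10291, 2022.
\bibitem{DMS} S. Dirksen, S. Mendelson and A. Stollenwerk. Fast metric embedding into the Hamming cube. \emph{SIAM J. Comput.} 53, 2024.
\bibitem{EW} E. Epperly and R. Webber. Sharp analysis of sketched least squares and randomized low-rank approximation. arXiv:2605.19096, 2026.
\bibitem{Gor} Y. Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. \emph{Lecture Notes in Math.} 1317, 1988.
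\bibitem{Jain} V. Jain, N. Pillai, A. Sah, M. Sawhney and A. Smith. Fast and memory-optimal dimension reduction using Kac's walk. arXiv:2003.10069, 2020.
\bibitem{KW} F. Krahmer and R. Ward. New and improved Johnson--Lindenstrauss embeddings via the restricted isometry property. \emph{SIAM J. Math. Anal.} 43, 2011.
\bibitem{LSS} Q. Le, T. Sarl\'os and A. Smola. Fastfood: approximate kernel expansions in loglinear time. arXiv:1408.3060, 2014.
\bibitem{Led} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. AMS, 2001.
\bibitem{LT} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{Nel} E. Nelson. The free Markoff field. \emph{J. Funct. Anal.} 12, 1973.
\bibitem{ORS} S. Oymak, B. Recht and M. Soltanolkotabi. Isometric sketching of any set via the restricted isometry property. \emph{Inf. Inference} 7, 2018. arXiv:1506.03521.
\bibitem{OTH} S. Oymak, C. Thrampoulidis and B. Hassibi. The squared-error of generalized LASSO: a precise analysis. arXiv:1311.0830, 2013.
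\bibitem{OT} S. Oymak and J. Tropp. Universality laws for randomized dimension reduction, with applications. \emph{Inf. Inference} 7, 2018.
\bibitem{PW} M. Pilanci and M. J. Wainwright. Randomized sketches of convex programs with sharp guarantees. arXiv:1404.7203, 2014.
\bibitem{RV} M. Rudelson and R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.} 61, 2008.
\bibitem{Sar} T. Sarl\'os. Improved approximation algorithms for large matrices via random projections. \emph{FOCS}, 2006.
\bibitem{SX} M. Sun and Z. Xu. Hadamard transforms for dimension reduction. arXiv:2610.25762, 2026.
\bibitem{Tal} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81, 1995.
\bibitem{TOH} C. Thrampoulidis, S. Oymak and B. Hassibi. Regularized linear regression: a precise analysis of the estimation error. \emph{COLT}, 2015.
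\bibitem{Yang} Y. Yang. Subspace embeddings with the rerandomized SRHT. arXiv:2609.13946, 2026.
\end{thebibliography}

\end{document}
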